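\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{note}[mydef]{Note}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{question}[mydef]{Question}
\theoremstyle{plain}
\newtheorem{theorem}[mydef]{Theorem}
\newtheorem{proposition}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sL}{\mathscr{L}}

\title{Hilbert's tenth problem for smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

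\begin{abstract}
We show that, over any number field, no algorithm decides whether a smooth projective hypersurface has a rational point. This holds for hypersurfaces of each fixed degree $d\ge 2n$ in $\PP^n$ once $n$ is large, and already for those with points everywhere locally. The main step is a smoothing theorem: every form of large enough degree is the restriction to a linear subspace of a non-singular form with no further rational zeros. We rely on two recent results, namely Vojta's height inequality and the Diophantine definition of $\ZZ$ in number fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hilbert's tenth problem over a ring asks for an algorithm which decides whether a polynomial equation has a solution in that ring. The answer is negative over $\ZZ$ by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{MAT}. A negative answer over $\QQ$ was recently obtained by OpenAI \cite{OA1}, and Bhargava and Burungale \cite{BB1,BB2} went on to show that $\ZZ$ is Diophantine in every number field $K$. By a reduction of Poonen \cite{PO2}, it follows that the existence of a $K$-point is undecidable for smooth projective varieties.

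These results leave open the classical case of a single non-singular form, that is, of a smooth hypersurface $X\subset\PP^n_K$ of degree $d$. When $n+1>(d-1)2^d$, the Hasse principle holds by work of Birch \cite{BIR} and Skinner \cite{SKI}, and this provides an algorithm. A conjecture of Colliot-Th\'el\`ene \cite{CT} predicts the same whenever $n\ge4$ and $d\le n$. Poonen's reduction does not reach hypersurfaces of any degree. It produces varieties fibred over a given one, whereas for $n\ge4$ every non-constant morphism from $X$ is finite. Moreover, such an $X$ is geometrically simply connected and has only constant Brauer classes \cite[App.~A]{PV}, so neither \'etale descent nor the Brauer--Manin obstruction can show that it violates the Hasse principle. Violations were deduced from Lang's conjectures by Sarnak and Wang \cite{SW} for hypersurfaces in $\PP^4$, and by Poonen \cite{PO1} for complete intersections.

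In this paper we give a negative answer to Hilbert's tenth problem for non-singular forms. Below, $h(F)$ denotes the sum of the logarithmic heights of the coefficients of $F$.

\begin{theorem}\label{thm:main1}
Let $K$ be a number field. There is an integer $n_0$ such that the following hold for all $n\ge n_0$ and all $d\ge 2n$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item No algorithm decides whether a smooth hypersurface of degree $d$ in $\PP^n_K$ has a $K$-point, even if the input is known to be everywhere locally soluble.
\item The set of non-singular forms of degree $d$ in $K[x_0,\dots,x_n]$ which violate the Hasse principle is not listable.
\item There is no computable function $\beta\colon\ZZ_{\ge0}\to\ZZ_{\ge0}$ with the following property: if a non-singular form $F$ of degree $d$ with $h(F)\le b$ has a zero in $\PP^n(K)$, then it has one of height at most $\beta(b)$.
\end{enumerate}
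\end{theorem}

Part (ii) says that no obstruction whose presence can be certified by a finite computation accounts for all failures of the Hasse principle among these hypersurfaces.

\begin{note}\label{note:inputs}
All four theorems of this introduction use the case of empty boundary of Vojta's main conjecture \cite{VOJ1}, a proof of which appears in the preprint \cite{OA2}. Theorems~\ref{thm:main1} and~\ref{thm:main2} also use the preprints \cite{BB1,BB2}. We state what we need as Theorems~\ref{thm:vojta} and~\ref{thm:BB}. These works are very recent and we have not verified their proofs, so the reader may prefer to view our results as consequences of those two statements.
\end{note}

The undecidability already occurs in a single one-parameter family. In fact, the soluble members of such a family may be prescribed at will, subject only to the obvious restriction.

\begin{theorem}\label{thm:main2}
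Let $\sL\subset K$ be a listable set. There is an integer $n_0$ with the following property. For all $n\ge n_0$ and $d\ge 2n$, there exists $F\in K[t,x_0,\dots,x_n]$, homogeneous of degree $d$ in $x_0,\dots,x_n$, such that for every $t\in K$ the hypersurface $X_t\subset\PP^n_K$ defined by $F(t,x)=0$
\begin{enumerate}[label=\emph{(\roman*)}]
\item is smooth and everywhere locally soluble;
\item has a $K$-point if and only if $t\in\sL$.
\end{enumerate}
\end{theorem}

\subsection*{Smoothing without new points}

Rather than map a hypersurface onto a given variety, we place the variety inside the hypersurface. The Bombieri--Lang conjecture confines the rational points of a smooth hypersurface of large degree to a proper closed subset. Our next result shows that this subset may be as complicated as one likes.

\begin{theorem}\label{thm:main3}
Let $m\ge1$ and let $V\subset\PP^m_K$ be a closed subscheme. There is an integer $d_0$ with the following property. For all $n\ge 2m+2$ and $d\ge\max\{2n,d_0\}$, there is a smooth, everywhere locally soluble hypersurface $X\subset\PP^n_K$ of degree $d$ such that
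\[
V\subset X\qquad\text{and}\qquad X(K)=V(K).
\]
Here $\PP^m$ is identified with the linear subspace $\Lambda\colon x_{m+1}=\dots=x_n=0$ of $\PP^n$.
\end{theorem}

Some care is needed in choosing $X$. Passing through a given rational point is one linear condition, so the hypersurfaces containing $V$ which do acquire new points are Zariski dense in their linear system. The following theorem, from which we deduce the other three, gives one perturbation that works for all forms at once.

\begin{theorem}\label{thm:main4}
Let $K$ be a number field, and let $m\ge0$, $n\ge 2m+2$ and $d\ge 2n$. There exist a constant $C$ and a polynomial $G\in\ZZ[w,x_0,\dots,x_n]$, homogeneous of degree $d$ in $x_0,\dots,x_n$ and lying in the ideal $(x_{m+1},\dots,x_n)$, with the following property. For every form $f\in K[x_0,\dots,x_m]$ of degree $d$ and every $w\in K$ with $h(w)\ge C(1+h(f))$, the form
\[
f(x_0,\dots,x_m)+G(w,x_0,\dots,x_n)
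\]
is non-singular, and all of its zeros in $\PP^n(K)$ lie on $\Lambda$.
\end{theorem}

To prove this, we perturb $f$ by a polynomial of degree $n+2$ in an auxiliary parameter $u$, whose coefficients are forms vanishing on $\Lambda$. For generic coefficients this defines a hypersurface in $\PP^1\times\PP^n$. We show that any subvariety of it which dominates $\PP^1$ and is not contained in $\PP^1\times\Lambda$ is of general type. Here we use the method of vector fields on a universal family, due to Clemens \cite{CLE}, Ein \cite{EIN} and Voisin \cite{VOI} (see also Siu \cite{SIU}), which we adapt to a family with a prescribed and arbitrarily singular linear section. Vojta's inequality then bounds the height of $u$ in terms of the other coefficients whenever there is a new rational point, so it remains to take $u$ large.

Letting coefficients of comparatively small height vary is the point of view of Diophantine approximation with moving targets \cite{VOJ2}. The idea of finding fibres without rational points by making the total space of a family of general type appears in work of Bresciani \cite{BRE}, who follows a strategy of Tao. His theorem concerns families over $\PP^1$ in which every subvariety of the generic fibre is of general type. We know such a property only for transcendental coefficients, and we pass to coefficients in $K$ by giving them rapidly increasing heights.

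The bound $d\ge2n$ comes from the geometric step. We do not treat smaller degrees, and we do not make $n_0$ or $C$ explicit.

\begin{question}
Does Theorem~\ref{thm:main1} hold throughout the general type range $d\ge n+2$?
\end{question}

Section~\ref{section:heights} collects what we need about heights, including a relative form of Vojta's inequality. Section~\ref{section:fields} is purely geometric and contains the construction of the vector fields. We combine the two in Section~\ref{section:smoothing} to obtain Theorem~\ref{thm:main4}. In Section~\ref{section:undec} we deduce Theorems~\ref{thm:main3}, \ref{thm:main2} and~\ref{thm:main1}, in that order.

\subsection*{Conventions}

\subsubsection*{Geometry}
All fields have characteristic zero, so a regular scheme of finite type over a field is smooth. Varieties are geometrically integral. We count $0$ as a form of every degree, and we call a form \emph{non-singular} if its partial derivatives have no non-trivial common zero over an algebraic closure. The singular forms of given degree in a given number of variables are the zeros of a polynomial in the coefficients, the \emph{discriminant}. We write $\sO(a,b)$ for the line bundle of bidegree $(a,b)$ on $\PP^1\times\PP^n$.

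\subsubsection*{Number theory}
Throughout, $K$ is a number field with completions $K_v$. We write $h$ for the absolute logarithmic Weil height on $K$ and on $\PP^n(K)$. For a tuple $y=(y_1,\dots,y_s)$ of elements of $K$ we put $h(y):=\sum_i h(y_i)$, and we identify a form with its tuple of coefficients. Given a divisor $D$ on a smooth projective variety over $K$, we let $h_D$ be an associated Weil height. The standard properties of these heights \cite[Thm.~B.3.2]{HS} are used without comment.

\subsubsection*{Computability}
Elements of $K$ are encoded by their coordinates in a fixed $\QQ$-basis. A set is \emph{listable} if it is recursively enumerable.

\section{Heights and lacunary tuples}\label{section:heights}

In this section we recall Vojta's inequality. We then explain how numbers of rapidly increasing height can stand in for algebraically independent ones.

\subsection{Vojta's inequality}

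The following is the case $D=0$ of \cite[Conj.~3.4.3]{VOJ1}.

\begin{theorem}[\cite{OA2}]\label{thm:vojta}
Let $\sY$ be a smooth projective variety over $K$ with canonical divisor $K_\sY$, let $H$ be an ample divisor on $\sY$, and let $\varepsilon>0$. Then
\[
h_{K_\sY}(P)\le\varepsilon h_H(P)+O(1)
\]
for all $P\in\sY(K)$ outside a proper closed subset of $\sY$.
\end{theorem}

We use it only through the following standard consequence.

\begin{proposition}\label{prop:relative}
Let $\sY$ be a smooth projective variety over $K$, and let $\pi\colon\sY\to\PP^N$ and $u\colon\sY\to\PP^1$ be morphisms. Assume that the generic fibre $Y$ of $\sY\to\pi(\sY)$ has big canonical bundle. Then there is a constant $c$ such that
\[
h(u(P))\le c\,\bigl(1+h(\pi(P))\bigr)
\]
for all $P\in\sY(K)$ outside a proper closed subset of $\sY$.
\end{proposition}

\begin{proof}
Let $H$ be an ample divisor on $\sY$, and let $L$ be a divisor in the class $\pi^*\sO(1)$. The restriction of $K_\sY$ to $Y$ is a canonical divisor of $Y$. By Kodaira's lemma, there is $q\ge1$ such that $(qK_\sY-H)|_Y$ has a non-zero section. Thus the coherent sheaf $\pi_*\sO_\sY(qK_\sY-H)$ is non-zero, and its twist by $\sO(b)$ has a non-zero global section for some $b\ge1$. In other words, $qK_\sY+bL-H$ is linearly equivalent to an effective divisor. Off the support of that divisor we have
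\[
h_H(P)\le q\,h_{K_\sY}(P)+b\,h(\pi(P))+O(1).
\]
Theorem~\ref{thm:vojta} with $\varepsilon=1/(2q)$ now gives $h_H(P)\le 2b\,h(\pi(P))+O(1)$ outside a proper closed subset. Since $H$ is ample, $h(u(P))\le c'h_H(P)+O(1)$ for some $c'>0$, and the result follows.
\end{proof}

\subsection{Generic sequences}

\begin{mydef}
A sequence of $K$-points of a variety $Z$ is \emph{generic} in $Z$ if each proper closed subset of $Z$ contains its $j$th term for only finitely many $j$.
\end{mydef}

\begin{lemma}\label{lem:generic}
Every infinite sequence of $K$-points of a variety $W$ has an infinite subsequence which is generic in some closed subvariety $Z\subset W$.
\end{lemma}

\begin{proof}
Since $W$ is noetherian, there is a minimal closed subset $Z$ containing the $j$th term for infinitely many $j$. Give $Z$ its reduced structure and retain those terms. By minimality, $Z$ is irreducible and each proper closed subset of $Z$ contains only finitely many terms. In particular $Z$ has a smooth $K$-point, so it is geometrically integral.
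\end{proof}

\begin{mydef}
Let $C\ge1$. A tuple $(y;z_1,\dots,z_r)\in K^s\times K^r$ is \emph{$C$-lacunary} if
\[
h(z_i)\ge C\bigl(1+h(y)+h(z_1)+\dots+h(z_{i-1})\bigr)\qquad\text{for }i=1,\dots,r.
\]
\end{mydef}

No condition is imposed on $y$, which will be the coefficient tuple of the form to be smoothed.

\begin{lemma}\label{lem:independent}
Let $(P_j)$ be a generic sequence in a variety $Z$ over $K$, and let $y=(y_1,\dots,y_s)$ and $z_1,\dots,z_r$ be regular functions on $Z$. Suppose that the value of $(y;z_1,\dots,z_r)$ at $P_j$ is $C_j$-lacunary, where $C_j\to\infty$. Then $z_1,\dots,z_r$ are algebraically independent over the subfield $K(y)$ of $K(Z)$.
\end{lemma}

\begin{proof}
Suppose that some $z_i$ is algebraic over $K(y,z_1,\dots,z_{i-1})$. Then there is a relation $\sum_{l=0}^b q_lz_i^l=0$ on $Z$, where the $q_l$ are polynomials over $K$ in $y,z_1,\dots,z_{i-1}$ and $q_b$ does not vanish identically on $Z$. By genericity, $q_b(P_j)\ne0$ for all large $j$. For such $j$, the usual bound for the height of a root of a polynomial shows that, at $P_j$,
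\[
h(z_i)\le\log2+\sum_{l=0}^b h(q_l)\le c\bigl(1+h(y)+h(z_1)+\dots+h(z_{i-1})\bigr),
\]
with $c$ independent of $j$. This is impossible once $C_j>c$.
\end{proof}

\section{Vector fields on the generic family}\label{section:fields}

In this section we study the generic perturbation of a fixed form. Let $k$ be a field, let $m\ge0$, $n\ge2m+2$ and $d\ge2n$, and set $e:=n+2$. Fix an arbitrary form $f\in k[x_0,\dots,x_m]$ of degree $d$.

Let $I_j\subset k[x_0,\dots,x_n]$ be the space of forms of degree $j$ vanishing on $\Lambda$. It is spanned by the monomials divisible by some $x_l$ with $l>m$. Introduce an indeterminate $a_{i,\alpha}$ for each $0\le i\le e$ and each monomial $x^\alpha\in I_d$. Let $M$ be the number of these indeterminates, and let $E$ be the field which they generate over $k$. Set
\[
A_i:=\sum_\alpha a_{i,\alpha}x^\alpha,\qquad
\Phi:=u_0^ef+\sum_{i=0}^e u_0^{e-i}u_1^iA_i .
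\]
Let $\sX\subset\PP^1_E\times\PP^n_E$ be the hypersurface $\Phi=0$. It has bidegree $(e,d)$ and dimension $n$. We write $u:=u_1/u_0$.

\begin{lemma}\label{lem:smooth}
The scheme $\sX$ is smooth over $E$. Consequently, the form $f+\sum_{i=0}^eu^iA_i$ over $E(u)$ is non-singular.
\end{lemma}

\begin{proof}
Consider the hypersurface $\Phi=0$ in $\A^M_k\times\PP^1_k\times\PP^n_k$, whose generic fibre over $\A^M_k$ is $\sX$. At a point with $x\notin\Lambda$, one of the derivatives $\partial\Phi/\partial a_{i,\alpha}=u_0^{e-i}u_1^ix^\alpha$ is non-zero. Hence $\sX$ is regular, and so smooth over $E$, away from $\PP^1\times\Lambda$.

Now fix a geometric point of $\PP^1\times\Lambda$. For $l>m$, the value of $\partial\Phi/\partial x_l$ at this point is a non-zero linear form in the $a_{i,\alpha}$. It involves only those $\alpha$ for which $x^\alpha$ is $x_l$ times a monomial in $x_0,\dots,x_m$. These $n-m$ linear forms therefore involve disjoint sets of variables, so they are independent. The locus in $\A^M_k\times\PP^1\times\Lambda$ where they all vanish thus has dimension $M-(n-m)+(m+1)<M$, and it does not dominate $\A^M_k$. So $\sX$ is also smooth at its points on $\PP^1\times\Lambda$.

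The form in the last assertion defines the generic fibre of $\sX\to\PP^1_E$, which is regular.
\end{proof}

It is essential for us to differentiate the coefficients as well as the variables, so we work with differentials over $k$. If $Y$ is any smooth $E$-scheme of pure dimension $s$, there is an exact sequence
\[
0\longrightarrow\Omega_{E/k}\otimes_E\sO_Y\longrightarrow\Omega_{Y/k}\longrightarrow\Omega_{Y/E}\longrightarrow0 .
\]
Thus $\Omega_{Y/k}$ is locally free of rank $M+s$, and
\begin{equation}\label{eqn:det}
\textstyle\bigwedge^{M+s}\Omega_{Y/k}\cong\omega_{Y/E}.
\end{equation}
Let $\sT$ be the dual of $\Omega_{\sX/k}$, that is, the sheaf of $k$-derivations of $\sO_\sX$.

\begin{lemma}\label{lem:fields}
Let $p$ be a point of the scheme $\sX$ at which $u_0\ne0$ and $x\notin\Lambda$, with residue field $\kappa$. Trivialise $\sO(1,1)$ at $p$. Then the $\kappa$-span of the values at $p$ of the global sections of $\sT\otimes\sO(1,1)$ contains the kernel of $du\colon\sT\otimes\kappa\to\kappa$.
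\end{lemma}

\begin{proof}
Choose $l>m$ with $x_l\ne0$ at $p$. We may take $u_0x_l$ as the trivialising section. Write the coordinates of $p$ as $(1:\tau)$ and $\xi=(\xi_0,\dots,\xi_n)$, with $\tau,\xi_j\in\kappa$ and $\xi_l=1$.

On the chart $u_0=x_l=1$ of $\PP^1_E\times\PP^n_E$, the differentials over $k$ are free on the $da_{i,\alpha}$, on $du$ and on the $dx_j$ with $j\ne l$. So an element of $\sT\otimes\kappa$ is a tuple
\[
\bigl(\dot A_0,\dots,\dot A_e,\ \dot u,\ (\dot x_j)_{j\ne l}\bigr)\in(I_d\otimes_k\kappa)^{e+1}\oplus\kappa\oplus\kappa^n
\]
annihilated by $d\Phi$. When $\dot u$ and all $\dot x_j$ vanish, this condition reads $\sum_i\tau^i\dot A_i(\xi)=0$.

Let $R:=E[u_0,u_1,x_0,\dots,x_n]$ with its usual bigrading. A $k$-derivation of $R$ which raises bidegrees by $(1,1)$ and annihilates $\Phi$ defines, by the quotient rule, a global section of $\sT\otimes\sO(1,1)$. For $Q=\sum_\alpha q_\alpha x^\alpha\in I_d\otimes_kE$, put
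\[
\partial_i[Q]:=\sum_\alpha q_\alpha\frac{\partial}{\partial a_{i,\alpha}},\qquad\text{so that}\qquad\partial_i[Q]\,\Phi=u_0^{e-i}u_1^iQ .
\]
This formula shows that each of the following derivations annihilates $\Phi$:
\begin{align*}
D_j&:=u_0x_l\Bigl(x_l\frac{\partial}{\partial x_j}-\partial_0\Bigl[x_l\frac{\partial f}{\partial x_j}\Bigr]-\sum_{i=0}^e\partial_i\Bigl[x_l\frac{\partial A_i}{\partial x_j}\Bigr]\Bigr)&&(j\ne l),\\
D'_{i,Q}&:=x_l\bigl(u_0\,\partial_{i+1}[Q]-u_1\,\partial_i[Q]\bigr)&&(0\le i<e,\ Q\in I_d),\\
D''_{j,P}&:=u_0\bigl(x_l\,\partial_0[Px_j]-x_j\,\partial_0[Px_l]\bigr)&&(j\ne l,\ P\in I_{d-1}).
\end{align*}
The forms in square brackets in $D_j$ vanish on $\Lambda$ because $l>m$. All three kinds of derivation have bidegree $(1,1)$, and their values at $p$ have $\dot u=0$.

Take an element of $\sT\otimes\kappa$ with $\dot u=0$. The value of $D_j$ has $\dot x_j=1$ and all other $\dot x_{j'}=0$. Subtracting a combination of these, we may assume that all $\dot x_j$ vanish. The value of $D'_{i,Q}$ has $\dot A_{i+1}=Q$ and $\dot A_i=-\tau Q$, and its other entries are zero. Using these for $i=e-1,\dots,0$ in turn, we may further assume that $\dot A_e=\dots=\dot A_1=0$. We are left with a form $\dot A_0\in I_d\otimes\kappa$ such that $\dot A_0(\xi)=0$.

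The value of $D''_{j,P}$ has $\dot A_0=P\cdot(x_j-\xi_jx_l)$, and its other entries are zero. Let $J\subset I_d\otimes\kappa$ be the span of these forms, so that $Px_j\equiv\xi_jPx_l\bmod J$ for all $P\in I_{d-1}$ and all $j$. Any monomial in $I_d$ can be written as $x_{j_1}x_{j_2}\cdots x_{j_d}$ with $j_1>m$. We apply the congruence to the last $d-1$ factors one at a time, and then to the first factor with $P=x_l^{d-1}\in I_{d-1}$. This gives
\[
x_{j_1}x_{j_2}\cdots x_{j_d}\equiv\xi_{j_2}\cdots\xi_{j_d}\,x_{j_1}x_l^{d-1}\equiv\xi_{j_1}\cdots\xi_{j_d}\,x_l^d\pmod J .
\]
By linearity, $\dot A_0\equiv\dot A_0(\xi)\,x_l^d=0\bmod J$, as required.
\end{proof}

We can now prove the geometric statement on which the paper rests.

\begin{proposition}\label{prop:gentype}
Let $Y$ be an integral smooth projective $E$-scheme, and let $g\colon Y\to\sX$ be an $E$-morphism which is birational onto its image. Assume that $Y$ dominates $\PP^1_E$ and that $g(Y)\not\subset\PP^1\times\Lambda$. Then $\omega_{Y/E}$ is big.
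\end{proposition}

\begin{proof}
Let $s:=\dim Y\ge1$ and $r:=n-s$. Let $p$ be the generic point of $g(Y)$. Its residue field $\kappa$ is the function field of $Y$, and Lemma~\ref{lem:fields} applies to it. The map $\Omega_{\sX/k}\otimes\kappa\to\Omega_{\kappa/k}$ is surjective. Dually, the space $T$ of $k$-derivations of $\kappa$ is a subspace of $\sT\otimes\kappa$ of codimension $r$.

The element $u\in\kappa$ is transcendental over $E$, hence over $k$, so $du$ does not vanish on $T$. Therefore $T+\ker(du)=\sT\otimes\kappa$. By Lemma~\ref{lem:fields}, there are global sections $\theta_1,\dots,\theta_r$ of $\sT\otimes\sO(1,1)$ whose values at $p$ span a complement of $T$. Contracting with $\theta_1,\dots,\theta_r$ and then pulling back differential forms to $Y$, we obtain homomorphisms
\[
g^*\textstyle\bigwedge^{M+n}\Omega_{\sX/k}\longrightarrow
g^*\bigl(\bigwedge^{M+s}\Omega_{\sX/k}\otimes\sO(r,r)\bigr)\longrightarrow
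\bigwedge^{M+s}\Omega_{Y/k}\otimes g^*\sO(r,r).
\]
Their composite is non-zero at the generic point, since the $\theta_i(p)$ together with a basis of $T$ form a basis of $\sT\otimes\kappa$.

By adjunction, $\omega_{\sX/E}$ is the restriction of $\sO(e-2,d-n-1)=\sO(n,d-n-1)$. Using \eqref{eqn:det} for $\sX$ and for $Y$, we thus have a non-zero homomorphism
\[
g^*\sO(s,\ d-2n+s-1)\longrightarrow\omega_{Y/E},
\]
and it suffices to show that its source is big. If $s\ge2$, then both entries are positive, so the source is the pullback of an ample bundle under a generically finite morphism. If $s=1$, then the second entry is non-negative and $Y$ dominates $\PP^1_E$, so the source has positive degree on the curve $Y$.
\end{proof}

\section{Smoothing a form}\label{section:smoothing}

The purpose of this section is to prove Theorem~\ref{thm:main4}. We keep the integers $m,n,d,e,M$ of Section~\ref{section:fields}, and we list the $a_{i,\alpha}$ in some fixed order as $a_1,\dots,a_M$. Let $S$ be the affine space over $K$ of tuples $(f;a_1,\dots,a_M,u)$, where $f$ is a form of degree $d$ in $x_0,\dots,x_m$. To such a tuple we attach the form
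\begin{equation}\label{eqn:F}
F:=f+\sum_{i=0}^eu^i\sum_\alpha a_{i,\alpha}x^\alpha .
\end{equation}

\begin{proposition}\label{prop:lacunary}
There is an integer $C\ge1$ such that, for every $C$-lacunary tuple $(f;a_1,\dots,a_M,u)\in S(K)$, the form \eqref{eqn:F}
\begin{enumerate}[label=\emph{(\roman*)}]
\item is non-singular;
\item has no zero in $\PP^n(K)\setminus\Lambda(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarging $C$ only strengthens the hypothesis, so we may treat the two parts separately.

Suppose that (i) fails for every $C$. Then there is a sequence in $S(K)$ whose $j$th term is $j$-lacunary and gives a singular form. By Lemma~\ref{lem:generic}, a subsequence is generic in a closed subvariety $Z\subset S$, and the discriminant of $F$ vanishes identically on $Z$. Let $k\subset K(Z)$ be the field generated over $K$ by the coefficients of $f$. By Lemma~\ref{lem:independent}, the functions $a_1,\dots,a_M,u$ are algebraically independent over $k$. Hence the form attached to the generic point of $Z$ is the one in Lemma~\ref{lem:smooth}. It is non-singular, which is a contradiction.

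Suppose now that (ii) fails for every $C$. Then there is a sequence of $K$-points of $S\times\PP^n$ whose $j$th term consists of a $j$-lacunary tuple and a zero $x\notin\Lambda$ of the attached form. Pass to a subsequence $(P_j)$ which is generic in a closed subvariety $Z\subset S\times\PP^n$. The equation $F(x)=0$ holds on $Z$, and $Z\not\subset S\times\Lambda$. Define $k\subset K(Z)$ as before. Lemma~\ref{lem:independent} shows that $a_1,\dots,a_M$ are algebraically independent over $k$, and that $u$ is transcendental over $E:=k(a_1,\dots,a_M)$. Let $\sX$ be the hypersurface of Section~\ref{section:fields} associated with $k$ and the tautological form $f$ over $k$.

Write $S=\A^N\times\A^1$, where $u$ is the last coordinate. Let $\sY$ be a projective resolution of singularities of the closure of $Z$ in $\PP^N\times\PP^1\times\PP^n$, and denote its three projections by $\pi$, $u$ and $x$. The function field of $\pi(\sY)$ is $E$. The generic fibre $Y$ of $\sY\to\pi(\sY)$ is an integral smooth projective $E$-scheme, and $(u,x)$ defines an $E$-morphism $g\colon Y\to\sX$. This morphism is birational onto its image, since $K(Z)$ is generated over $E$ by $u$ and the ratios of the coordinates of $x$. Moreover, $Y$ dominates $\PP^1_E$ and $g(Y)\not\subset\PP^1\times\Lambda$. By Proposition~\ref{prop:gentype}, the canonical bundle of $Y$ is big.

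By genericity, all but finitely many $P_j$ lift to $K$-points of $\sY$ outside the exceptional set of Proposition~\ref{prop:relative}. At these points we have
\[
h(u)\le c\bigl(1+h(f)+h(a_1)+\dots+h(a_M)\bigr),
\]
with $c$ independent of $j$. This contradicts lacunarity when $j$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main4}]
Let $C$ be as in Proposition~\ref{prop:lacunary}. Define integers $b_1,\dots,b_{M+1}$ by
\[
b_1:=1,\qquad b_i:=C(1+b_1+\dots+b_{i-1})\quad\text{for }i\ge2.
\]
Let $G\in\ZZ[w,x_0,\dots,x_n]$ be obtained from the double sum in \eqref{eqn:F} by substituting $a_i=w^{b_i}$ for $1\le i\le M$ and $u=w^{b_{M+1}}$. It lies in the ideal $(x_{m+1},\dots,x_n)$.

Let $f$ and $w\in K$ satisfy $h(w)\ge C(1+h(f))$. This is the first of the inequalities defining $C$-lacunarity for the tuple $(f;w^{b_1},\dots,w^{b_{M+1}})$. It also gives $1+h(f)\le h(w)$, so for $i\ge2$ we have
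\[
C\Bigl(1+h(f)+\sum_{j<i}h(w^{b_j})\Bigr)\le C\Bigl(1+\sum_{j<i}b_j\Bigr)h(w)=h(w^{b_i}).
\]
The tuple is therefore $C$-lacunary, and Proposition~\ref{prop:lacunary} applies to $f+G(w,x)$.
\end{proof}

\section{Undecidability}\label{section:undec}

In this section we apply Theorem~\ref{thm:main4} to singular forms which encode a given Diophantine problem. We first replace a system of equations by one form of any large degree, arranging local solubility at the same time.

\begin{lemma}\label{lem:oneform}
Let $m\ge1$ and let $\Gamma\subset\A^1_K\times\PP^m_K$ be a closed subscheme, with fibres $\Gamma_t$ over $\A^1$. There is an integer $d_0$ with the following property. For each $d\ge d_0$, there exists $f\in K[t,x_0,\dots,x_m]$, homogeneous of degree $d$ in $x_0,\dots,x_m$ and vanishing on $\Gamma$, such that for every $t\in K$ the form $f_t:=f(t,x)$
\begin{enumerate}[label=\emph{(\roman*)}]
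\item has $\Gamma_t(K)$ as its set of zeros in $\PP^m(K)$;
\item has a zero in $\PP^m(K_v)$ for every place $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le r\le q$, restrict the norm of a degree $q$ extension of $K$ to a subspace of dimension $r$. This gives a form $\nu_{r,q}$ of degree $q$ in $r$ variables with no non-trivial zero over $K$.

Choose equations $g_1,\dots,g_r\in K[t,x_0,\dots,x_m]$ for $\Gamma$ which are homogeneous of a common degree in $x$, and set $f':=\nu_{r,r}(g_1,\dots,g_r)$. Then $f'$ vanishes on $\Gamma$ and satisfies (i).

Next, choose $\lambda,\mu\in K^*$ independent modulo squares. At every non-archimedean place $v\nmid2$ where both are units, one of $\lambda,\mu,\lambda\mu$ is a square in $K_v$. By weak approximation, there is a non-square $\rho\in K^*$ which is a square at each of the finitely many remaining places. The subscheme of $\PP^m_K$ defined by
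\[
x_2=\dots=x_m=0,\qquad\prod_{\gamma\in\{\lambda,\mu,\lambda\mu,\rho\}}(x_0^2-\gamma x_1^2)=0
\]
has a point over every $K_v$ and none over $K$. The construction of the previous paragraph gives a form $f''\in K[x_0,\dots,x_m]$ which vanishes on this subscheme and has no zero in $\PP^m(K)$.

Finally, take $f:=f'\cdot f''\cdot\nu_{m+1,q}(x_0,\dots,x_m)$. As $q$ ranges over the integers $q\ge m+1$, we obtain every large degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Apply Lemma~\ref{lem:oneform} to $\Gamma=\A^1\times V$, and let $f_0$ be the resulting form of degree $d$ at $t=0$. Let $X$ be defined by $f_0+G(w,x)$, where $G$ is as in Theorem~\ref{thm:main4} and $w\in K$ has large height. Then $X$ is smooth and $X(K)\subset\Lambda(K)$. As $X\cap\Lambda$ is defined by $f_0$, the hypersurface $X$ contains $V$, is everywhere locally soluble, and satisfies $X(K)=V(K)$.
\end{proof}

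For Theorem~\ref{thm:main2} we need two further results. The first is due to Bhargava and Burungale, whose proof for general $K$ uses the $abc$ inequality. The second is due to Poonen, and it allows us to compactify without creating rational points.

\begin{theorem}[\cite{BB1,BB2}]\label{thm:BB}
Every listable set $\sL\subset K$ is Diophantine. That is, there is a closed subscheme $U\subset\A^1_K\times\A^s_K$ for some $s$ such that $\sL$ is the image of $U(K)$ under the first projection.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.3]{PO2}}]\label{thm:poonen}
Let $\overline U$ be a projective $K$-scheme and let $U\subset\overline U$ be open. There exist a projective $K$-scheme $V$ and a morphism $V\to\overline U$ under which the image of $V(K)$ is $U(K)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Take $U$ as in Theorem~\ref{thm:BB}, and let $\overline U$ be its closure in $\PP^1\times\PP^s$. Theorem~\ref{thm:poonen} gives a closed subscheme $V\subset\PP^m_K$, for some $m\ge1$, and a morphism
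\begin{equation}\label{eqn:phi}
\varphi\colon V\to\PP^1_K\qquad\text{with}\qquad\varphi(V(K))=\sL .
\end{equation}
Let $\Gamma\subset\A^1\times\PP^m$ be the part of the graph of $\varphi$ lying over $\A^1$. Then $\Gamma_t(K)\ne\emptyset$ if and only if $t\in\sL$. Take $d_0$ as in Lemma~\ref{lem:oneform}, and set $n_0:=\max\{2m+2,d_0\}$.

Given $n\ge n_0$ and $d\ge2n$, take $f$ as in Lemma~\ref{lem:oneform}, and take $C$ and $G$ as in Theorem~\ref{thm:main4}. The coefficients of $f_t$ are polynomials in $t$, so there is a constant $c$ with $1+h(f_t)\le c(1+h(t))$ for all $t\in K$.

Choose a non-archimedean place $v$ and $\varpi\in K$ with $v(\varpi)=1$, and put $\psi(t):=t^2+\varpi^{-1}$. For $t\in K$ we have $v(t^2)\ne-1$, so $v(\psi(t))<0$. Hence $h(\psi(t))$ is bounded below on $K$ by a positive constant. Since also $h(\psi(t))=2h(t)+O(1)$, there is $\delta>0$ such that $h(\psi(t))\ge\delta(1+h(t))$ for all $t\in K$. Fix an integer $b\ge Cc/\delta$. Then
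\[
h\bigl(\psi(t)^b\bigr)\ge C\bigl(1+h(f_t)\bigr)\qquad\text{for all }t\in K.
\]
Define
\[
F(t,x_0,\dots,x_n):=f(t,x_0,\dots,x_m)+G\bigl(\psi(t)^b,x_0,\dots,x_n\bigr).
\]
For every $t\in K$, Theorem~\ref{thm:main4} shows that $X_t$ is smooth and that its $K$-points are the zeros of $f_t$ in $\Lambda(K)$. By Lemma~\ref{lem:oneform}, we have $X_t(K)=\Gamma_t(K)$ and $X_t$ is everywhere locally soluble.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $\sL\subset\ZZ$ be a listable set which is not computable, so that $\ZZ\setminus\sL$ is not listable. Take $n_0$ as in Theorem~\ref{thm:main2}. For given $n\ge n_0$ and $d\ge2n$, fix the polynomial $F$ supplied by that theorem. The map sending $t\in\ZZ$ to the form $F(t,x)$ is computable.

An algorithm as in (i), applied to the $X_t$, would decide membership of $\sL$. This proves (i). For $t\in\ZZ$, the form $F(t,x)$ violates the Hasse principle exactly when $t\notin\sL$. If the set in (ii) were listable, then so would be $\ZZ\setminus\sL$, which proves (ii). Finally, one can compute an upper bound for the height of a given form, and a finite subset of $\PP^n(K)$ containing all points up to a given height. A function as in (iii) would thus give an algorithm as in (i).
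\end{proof}

\begin{remark}
Mazur \cite{MAZ} conjectured that, for a variety $X$ over $\QQ$, the closure of $X(\QQ)$ in $X(\RR)$ has finitely many connected components. Theorem~\ref{thm:BB} disproves this, and we can now see that it fails even for smooth hypersurfaces. Take $K=\QQ$ and $\sL=\ZZ$ in \eqref{eqn:phi}, and let $X$ be obtained from $V$ by Theorem~\ref{thm:main3}. The closure of $X(\QQ)=V(\QQ)$ lies in $V(\RR)$. The map $\varphi$ sends it continuously into $\ZZ\cup\{\infty\}$ and attains every integer, so it has infinitely many components.
\end{remark}

\end{document}
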